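# Exponential suppression of bit and phase flip errors on a chain of qubits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Useful quantum algorithms need logical error rates far below those of physical gates, and the cost of reaching them depends on how quickly errors fall as qubits are added. On a 1D chain of $n$ qubits, the repetition code suppresses logical errors exponentially in $n$, but it protects one logical qubit against one type of error. Known local schemes that protect against both types converge more slowly. Here, we construct a fixed circuit of nearest-neighbor gates on a chain that suppresses all logical errors exponentially in $n$. For any $R<1$, it stores at least $Rn$ logical qubits, has fault distance proportional to $n$, and has a noise threshold independent of $n$. As a result, storing $k$ qubits for time $T$ with error $\varepsilon$ at physical error rate $p$ takes $O(k+\log(T/\varepsilon)/\log(1/p))$ qubits on a chain. No connectivity can improve this by more than a constant factor. The result is a theorem about scaling: we report no experiments or simulations, and the threshold we prove is far below the error rates of current hardware.

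## I. Introduction

The performance of quantum error correction (QEC) is commonly summarized by writing the logical error per round as

$$\epsilon_L=C/\Lambda^{(d+1)/2},\tag{1}$$

where $d$ is the distance and $\Lambda$ is the suppression factor. Google Quantum AI observed this law, with $\Lambda\approx3$, in repetition codes on chains of up to 21 superconducting qubits [1]. There $d=(n+1)/2$, so the suppression is exponential in the number of qubits. However, each code handles either bit flips or phase flips.

Later experiments reached $\Lambda=2.14$ in the surface code [2] and $\Lambda\approx9.5$ in a repetition code [3], without changing the underlying tradeoff. The surface code handles both types of error, but needs a 2D grid and has $d\sim\sqrt n$ [4]. More generally, stabilizer codes with local checks have bounded distance in 1D and obey $kd^2=O(n)$ in 2D [5].

Circuits can evade these bounds by measuring nonlocal checks slowly. Concatenation on a line gives error $\exp(-n^{\alpha})$ with $\alpha<1$, at vanishing encoding rate [6]. The closest earlier result is that of Gidney and Bergamaschi [7], whose memory on a line has rate above $1/20$ and error $\exp(-\exp(\Omega(\log^{1/3}n)))$. Constant rate with error $e^{-\Omega(n)}$ is known when long-range gates are available [8]. We know of no earlier scheme that reaches $e^{-\Omega(n)}$ for both error types with local gates in 1D or 2D, even for one logical qubit.

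In this work, we prove a bound of the form of Eq. (1) on a chain, for arbitrary errors, with both $d$ and $k$ proportional to $n$. The circuit has two parts: an inner hierarchy of error-detecting codes and a single random outer code. When an inner block fails, it may damage every qubit it holds, so counting damaged qubits gives a weak bound. We instead count the fault patterns that can pass through the inner hierarchy unnoticed. They are so few that a random outer code catches every harmful one with fewer than $\gamma n$ faults, for a constant $\gamma>0$.

Most ingredients have precedents. Concatenating codes of growing rate is due to Yamasaki and Koashi [9] and was adapted to a line in Ref. [7]. Concatenated distance-2 codes were used by Knill and by Goto [10]. Our gadgets use flags [11] and round-robin gates [12]. The analysis draws on level reduction [13], the counting of irreducible undetectable errors [14], weight enumerators for faults [15], and random CSS codes [16]. Our contribution is the circuit as a whole, and the counting bound that lets the outer code reach linear fault distance.

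## II. QEC on a chain

In each time step, every qubit takes part in exactly one *location*. A location is a CNOT, SWAP or identity gate on two neighbors, an idle, or a nondestructive single-qubit measurement of $X$ or $Z$.

The noise is *local stochastic*. A random set $\Phi$ of locations, independent of the stored state, is faulty, and

$$\Pr[\Phi\supseteq B]\le p^{|B|}\quad\text{for every set of locations }B.\tag{2}$$

Faulty locations act arbitrarily on their qubits, their outcome bits and a shared environment. This includes independent depolarizing noise of the kind modeled in Ref. [1].

A memory experiment starts from an encoded state and runs $T$ identical noisy rounds. It ends with one noiseless syndrome measurement and a Pauli correction. As in Refs. [7, 8], the ideal endpoints serve to define the logical error, and classical processing is reliable. There is no feedback during the rounds.

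We describe the construction using circuits on a line of *registers* of $m$ qubits each. The locations of such a circuit are:

- idles, and swaps of neighboring registers;
- gates $\mathrm{CX}[A]:|x,y\rangle\mapsto|x,y+Ax\rangle$ on neighboring registers, in either direction, for any binary $m\times m$ matrix $A$;
- *tests*, which measure every qubit of a register in the $Z$ basis, or every qubit in the $X$ basis.

For $m=1$, this is a physical circuit. We only test registers whose ideal state is $|0\rangle^{\otimes m}$ or $|+\rangle^{\otimes m}$, respectively, so every outcome is 0 when there are no faults.

**Inner hierarchy.** Fix $0<R<1$ and let $\delta=1-R$. Choose an even integer $N_0\ge32/\delta$, and set

$$N_\ell=2^\ell N_0,\qquad L=\lceil\log_2(2\log_2n)\rceil.$$

A level-0 register is one qubit. A level-$(\ell+1)$ register is stored in a *block* of $N_\ell$ consecutive level-$\ell$ registers. Two of these are ancillas. The others hold interleaved copies of the $[[N_\ell-2,N_\ell-4,2]]$ code.

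A level-$L$ register therefore holds $m_L=\prod_{\ell<L}(N_\ell-4)$ qubits and occupies $b_L=\prod_{\ell<L}N_\ell$ sites, where

$$\frac{m_L}{b_L}\ge1-\frac{8}{N_0}\ge1-\frac\delta4,\qquad b_L=e^{O((\log\log n)^2)}=n^{o(1)}.\tag{3}$$

Section S1 turns a level-$(\ell+1)$ circuit $\mathcal C_{\ell+1}$ into a level-$\ell$ circuit $\mathcal C_\ell$, using at most $9N_\ell^2$ steps per simulated step. It remains to specify $\mathcal C_L$. The physical circuit is then $\mathcal C_0$.

**Outer code.** Take $M=\lfloor n/b_L\rfloor$ level-$L$ registers, leave any remaining sites unused, and let $\rho=\lfloor\delta M/8\rfloor$. The leftmost $\rho$ registers hold $r=\rho m_L$ measure qubits in $|+\rangle$. The rightmost $\rho$ registers hold $r$ measure qubits in $|0\rangle$. The rest hold $n_D=(M-2\rho)m_L$ data qubits.

Draw $H=(H_X,H_Z)$ uniformly from the pairs of binary $r\times n_D$ matrices with $H_XH_Z^{\mathsf T}=0$. The data are encoded in the CSS code with these checks. One round of $\mathcal C_L$ is as follows.

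1. Test all measure registers.
2. Move the left measure registers through the data with at most $M$ layers of parallel swaps, so that each meets each data register once. Before each layer, spend $m_L^2$ steps running through the pairs of qubits in every two registers about to be swapped. For each pair, apply a CNOT from the measure qubit to the data qubit if the corresponding entry of $H_X$ is 1, and $\mathrm{CX}[0]$ otherwise. Finally, undo the swaps.
3. Do the same with the right measure registers and $H_Z$, with CNOTs from data to measure qubits.
4. Test all measure registers.

Each location of $\mathcal C_L$ depends on at most one entry of $H$. The arrangement of locations, at every level, is independent of $H$.

A round of $\mathcal C_L$ has at most $8Mm_L^2$ steps, and hence at most $8n^2$ locations. Its physical depth is at most $8Mm_L^2\cdot9^Lb_L^2=n^{1+o(1)}$. By Eq. (3), for large $n$,

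$$k\ge n_D-2r\ge(1-\delta/2)Mm_L\ge Rn,\qquad r\ge\delta n/16.\tag{4}$$

The *full code* is the stabilizer code defined by the checks of all levels, together with the states of all ancillas and measure qubits.

## III. Correlations in undetected faults

We next characterize the faults that escape detection. A *pattern* $F$ assigns to each location a Pauli error acting after it, and a set of outcome flips if the location is a test. Its weight $|F|$ is the number of locations with a nontrivial assignment. The list of outcomes, or *record*, and the final Pauli error are linear in $F$ over $\mathbb F_2$. We ignore global phases.

We use four terms for patterns.

- A pattern is *undetectable* if its record is zero and its final error commutes with all stabilizers.
- An undetectable pattern is *null* if its final error is a stabilizer.
- An undetectable pattern that is not null is *harmful*.
- A nonzero undetectable pattern is *irreducible* if no restriction to a nonempty proper subset of its support is undetectable.

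By linearity, every undetectable pattern is a disjoint sum of irreducible restrictions. If it is harmful, so is one of them. The *fault distance* $d$ is the least weight of a harmful pattern, over all numbers of rounds.

The faults of an irreducible harmful pattern must cluster at every scale, because the inner hierarchy detects any isolated fault that has an effect. The following statement makes this quantitative. Define the constant

$$z=\frac1{60c_0},\qquad c_0=64e\,(24N_0^3)^2.\tag{5}$$

**Proposition 1.** *Fix the number of rounds. There is a family $\mathcal F$ of physical patterns, and for each $F\in\mathcal F$ a set $B(F)$ of locations of $\mathcal C_L$, both independent of $H$, with the following properties.*

*(a) For every set $B$,*

$$\sum_{F\in\mathcal F:\,B(F)=B}(2z)^{|F|}\le\left(\frac1{40n^2}\right)^{|B|}.$$

*(b) If $F$ is irreducible and harmful for $H$, then $F\in\mathcal F$, and $F$ has the same logical effect as a harmful pattern $f$ of $\mathcal C_L$. This $f$ is determined by $F$ and the entries of $H$ used at $B(F)$.*

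Irreducible patterns are also connected in time.

**Proposition 2.** *An irreducible pattern has a fault in every round between its first and last faulty rounds. Deleting the fault-free rounds before and after these preserves irreducibility and harmfulness.*

We prove Proposition 2 in Sec. S2 and Proposition 1 in Secs. S3 and S4.

## IV. Logical errors on the chain

We decode by finding a pattern of minimum weight that reproduces the record and the final syndrome. We then undo the final error of that pattern.

**Theorem.** *For every $0<R<1$ there are constants $p_0,\gamma>0$ such that the following holds for all sufficiently large $n$, and for all but a fraction $2^{-\Omega(n)}$ of the choices of $H$. The circuit of Sec. II stores $k\ge Rn$ logical qubits and has fault distance $d\ge\gamma n$. For every $T$ and all local stochastic noise with $p\le p_0$, the entire logical state is recovered exactly after $T$ rounds, except with probability*

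$$P_{\rm error}\le T\,\Lambda^{-\lceil d/2\rceil},\qquad\Lambda=p_0/p.\tag{6}$$

*Proof.* We first show that a fixed pattern $f$ of $\mathcal C_L$ is rarely harmful. The left measure qubits are only ever controls, so their $X$ errors come from $f$ alone. The data acquire $X$ errors only from $f$ and from those qubits. The final $X$ error $x$ on the data is therefore a function of $f$ and $H_X$, and does not depend on $H_Z$.

Given $H_X$, the rows of $H_Z$ are independent and uniform in $\ker H_X$. If $x$ is outside the row space of $H_X$, then $H_Zx=0$ has probability $2^{-r}$. The same holds with $X$ and $Z$ exchanged. A harmful pattern requires one of these two events, so

$$\Pr_H[f\text{ is harmful}]\le2^{1-r}.$$

Now fix a physical pattern $F\in\mathcal F$. The entries of $H$ used at $B(F)$ take at most $2^{|B(F)|}$ joint values. Proposition 1(b) thus leaves at most that many candidates for $f$, and

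$$\Pr_H[F\text{ is irreducible and harmful}]\le2^{|B(F)|+1-r}.\tag{7}$$

Let $\mathcal I_t$ be the set of irreducible harmful patterns of the $t$-round experiment that have a fault in every round. Define

$$W=\sum_{t\ge1}\sum_{F\in\mathcal I_t}z^{|F|}.$$

Each $F\in\mathcal I_t$ has $|F|\ge t$, so $z^{|F|}\le2^{-t}(2z)^{|F|}$. We apply Eq. (7) and Proposition 1(a), and sum over all subsets $B$ of the at most $8n^2t$ locations of $\mathcal C_L$:

$$\mathbb E_HW\le2^{1-r}\sum_{t\ge1}2^{-t}\left(1+\frac1{20n^2}\right)^{8n^2t}\le2^{1-r}\sum_{t\ge1}\left(\frac34\right)^t=6\cdot2^{-r}.\tag{8}$$

Here we used $e^{2/5}<3/2$. By Markov's inequality, $W\le2^{-r/2}$ for all but a fraction $6\cdot2^{-r/2}$ of the choices of $H$. Fix such a choice.

By Proposition 2, every irreducible harmful pattern is a time translate of one counted in $W$. Hence $z^d\le2^{-r/2}$, and Eq. (4) gives

$$d\ge\gamma n,\qquad\gamma=\frac{\delta}{32\log_2(1/z)}.\tag{9}$$

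For the same reason, the sum of $z^{|G|}$ over the irreducible harmful patterns $G$ of the $T$-round experiment is at most $TW\le T$.

Suppose now that the decoder fails on some pattern $F$ supported in $\Phi$, and returns $F'$. Then $F+F'$ is harmful, so it has an irreducible harmful restriction $G$. The pattern $F'+G$ also reproduces the observations. It equals $F$ on the support of $G$, and $F'$ elsewhere.

Since $F'$ has minimum weight, $F$ has at least as many faults as $F'$ on the support of $G$. Every location of that support is faulty in $F$ or in $F'$. Thus $\Phi$ contains at least half of the support of $G$.

Set $p_0=z^2/4$. For a given $G$ of weight $g\ge d$, Eq. (2) bounds the probability of this event by

$$2^gp^{\lceil g/2\rceil}\le(2\sqrt{p_0})^g\Lambda^{-\lceil d/2\rceil}=z^g\Lambda^{-\lceil d/2\rceil}.$$

Summing over $G$ shows that, except with the probability in Eq. (6), the decoder succeeds on every Pauli pattern supported in $\Phi$.

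For such a set $\Phi$, arbitrary faults are corrected too. Treat each measurement as a coherent copy onto its outcome bit, purify the faults, and expand them in Pauli operators with coefficients acting on the environment. Each term has a definite record, so a $Z$ on an outcome bit is only a sign. After correction, each term acts on the code space as a scalar. The logical state is therefore unchanged, including any entanglement with a reference. ∎

## V. Qubit budgeting and projected performance

The theorem determines, up to a constant factor, how many qubits a memory on a chain needs. Take $R=1/2$.

**Corollary.** *Let $p\le p_0/2$ and $\varepsilon\le1/4$. A chain of*

$$n=O\!\left(k+\frac{\log(T/\varepsilon)}{\log(1/p)}\right)\tag{10}$$

*qubits stores $k\ge1$ logical qubits for at least $T$ time steps with error at most $\varepsilon$. Decoding takes time polynomial in $k$, $T$ and $1/\varepsilon$. Any memory with the same error guarantee, with any connectivity, needs this many qubits up to a constant factor.*

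*Proof.* Split the chain into segments of length

$$s=O\!\left(1+\frac{\log(kT/\varepsilon)}{\log\Lambda}\right),$$

chosen so that the theorem applies and $\Lambda^{-\gamma s/2}\le\varepsilon/(kT)$. We need $\lceil2k/s\rceil\le k$ segments. The total error is at most $\varepsilon$, and the total length is at most $2k+s$. Since $\Lambda\ge2$ and $p_0$ is constant, $\log\Lambda=\Theta(\log(1/p))$. This gives Eq. (10).

To decode a segment, process its locations in time order. For each of the $4^s$ Pauli errors, keep the least number of faults that produces this error and the outcomes seen so far. At the end, choose the cheapest error with the observed final syndrome. This takes $T\,4^s\,\mathrm{poly}(s)$ arithmetic operations, which is polynomial in $kT/\varepsilon$.

The converse is a standard argument; see Refs. [17, 18]. Let each location, independently with probability $p$, replace its qubits by maximally mixed states. In each step, all qubits are replaced with probability at least $p^n$. Only classical information survives such a step, which limits the entanglement fidelity to $1/2$. Hence

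$$2\varepsilon\ge1-(1-p^n)^T,$$

which implies $Tp^n\le4\varepsilon$. Also $n\ge k$, since $n$ qubits and a classical record give entanglement fidelity at most $2^{n-k}$. ∎

At fixed $p$, Eq. (10) matches the qubit count that Ref. [8] obtains with long-range gates. It also holds on a 2D grid, by laying the chain along a path through the grid. Separate surface code patches use on the order of $k\log^2(kT/\varepsilon)$ qubits for the same task.

These gains have three costs.

1. **The constants are poor.** For $R=1/2$ and $N_0=64$, our formulas give $p_0\approx10^{-36}$ and $\gamma\approx3\times10^{-4}$. We have not optimized them, and they imply no improvement in the measured $\Lambda$ of any device.
2. **Rounds are deep.** A round takes $n^{1+o(1)}$ steps, all of them noisy. Some growth in depth is unavoidable for local error correction at constant rate [19].
3. **Decoding is slower.** Our decoder is polynomial in $1/\varepsilon$, but exponential in the length of a segment. The decoders of Refs. [7, 8] are polynomial in the number of qubits.

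## VI. Conclusion and outlook

We have shown that the scaling of the repetition code, exponential in the number of qubits on a chain, can be kept while protecting against both bit and phase flips. The same chain can store a number of logical qubits proportional to its length. At sufficiently weak noise, nearest-neighbor connectivity in 1D thus costs only a constant factor in the size of a quantum memory.

Several problems remain. The most pressing are to raise the proven threshold, to find a decoder polynomial in $n$, and to replace the random outer code with an explicit one. We have not treated noisy encoding, logical readout or logical gates. Finally, Eq. (2) does not cover the device-wide bursts reported in Ref. [1], which would impose an error floor on this circuit as well.

---

# Supplementary information

## S1. Circuits for the inner hierarchy

Fix a level $\ell$, with registers of $m$ qubits. Write $N=N_\ell$ and $q=N-2$, which is even.

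**Blocks.** A block consists of registers $a_0,a_+,D_1,\dots,D_q$, in this order. Registers keep their names when swapped.

For $J\subseteq\{1,\dots,q\}$ and $\xi\in\mathbb F_2^m$, let $X_J(\xi)$ apply $X$ to the qubits selected by $\xi$ in each $D_j$ with $j\in J$. Define $Z_J(\xi)$ likewise. The block stabilizer group $S$ is generated by:

- $Z$ on each qubit of $a_0$, and $X$ on each qubit of $a_+$;
- all $X_J(\xi)$ and $Z_J(\xi)$ with $J=\{1,\dots,q\}$.

The logical operators are $X_{\{i,q\}}(\xi)$ and $Z_{\{i,q-1\}}(\xi)$ for $i\le q-2$. No nontrivial error on a single data register commutes with $S$.

**Sweeps.** An *$X$ sweep* over $J$ has five stages.

1. Test $a_0$ in the $Z$ basis and $a_+$ in the $X$ basis.
2. Apply $\mathrm{CX}[I]$ from $a_+$ to $a_0$.
3. For $j=1,\dots,q$, apply $\mathrm{CX}[I]$ from $a_+$ to $D_j$ if $j\in J$, and then swap $a_+$ with $D_j$ in either case. Afterwards, swap $a_+$ back to its place. Throughout this stage, $a_0$ idles.
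4. Repeat stage 2.
5. Repeat stage 1.

We call $a_+$ the *traveler* and $a_0$ the *flag*. In a *$Z$ sweep*, their roles are exchanged. The two ancillas are swapped after stage 1 and again before stage 5, and stage 3 uses gates from $D_j$ to $a_0$. Stages 2 and 4 are unchanged. Apart from the two extra swaps, this is the Hadamard dual of the $X$ sweep. We pad both kinds to $3q+6=3N$ steps.

The CX gates of a sweep commute, and stages 2 and 4 cancel. For any incoming Pauli error, a fault-free sweep therefore has two properties.

- **(P1)** The two results of the flag agree. The two results of the traveler differ by the sum over $J$ of the data errors of the opposite Pauli type.
- **(P2)** The data error changes at most by one of the swept operators, $X_J(\xi)$ or $Z_J(\xi)$.

A *check* is an $X$ sweep followed by a $Z$ sweep, both over all data registers.

**Gadgets.** Each location of $\mathcal C_{\ell+1}$ is replaced by a gadget.

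- *Idle.* All registers of the block idle.
- *Swap.* The two blocks pass through each other by $N^2$ swaps. Each swap involves one register from each block.
- *$\mathrm{CX}[\bar A]$.* Let the columns of $G_X$ and $G_Z$ be the supports of the logical $X$ and $Z$ operators, and put $A=G_X\bar AG_Z^{\mathsf T}$. The map $(x,y)\mapsto(x,y+Ax)$ on the data of the two blocks preserves both codes and implements $\mathrm{CX}[\bar A]$. It is a product of commuting gates $\mathrm{CX}[A_{ji}]$, from $D_i$ in the control block to $D_j$ in the target block, where the $A_{ji}$ are the $m\times m$ blocks of $A$. We pass the blocks through each other, apply each gate when its registers meet, and pass them back. Gates with $A_{ji}=0$ are kept, so the arrangement of locations does not depend on $\bar A$.
- *Test.* For a $Z$ test, run two consecutive $Z$ sweeps over $\{i,q-1\}$ for each $i\le q-2$. For an $X$ test, use $X$ sweeps over $\{i,q\}$.

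We pad every gadget with idles to $6N^2$ steps. One step of $\mathcal C_{\ell+1}$ becomes **four checks on every block, followed by the gadgets**. This takes $24N+6N^2\le9N^2$ steps.

Every swept operator stabilizes the ideal state at the time it is swept. For a test gadget, this holds because the simulated test has ideal outcome 0. By induction from $\mathcal C_L$ downward, all tests at all levels have ideal outcome 0.

## S2. Propagation without faults

An error that commutes with $S$ has a logical class, which is a Pauli operator on the level-$(\ell+1)$ register. Suppose such an error enters a fault-free test gadget, and the simulated test would return $(\zeta_1,\dots,\zeta_{q-2})$ with $\zeta_i\in\mathbb F_2^m$. By (P1), all flags read zero, and the traveler's four results in the $i$th pair of sweeps are

$$(0,\zeta_i,\zeta_i,0).\tag{S1}$$

Let $\iota$ map records of $\mathcal C_{\ell+1}$ to records of $\mathcal C_\ell$ by writing Eq. (S1) in each test gadget and zeros elsewhere. It is linear and injective.

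**Lemma S1.** *Consider circuits without faults.*

*(a) A check has zero record if and only if the incoming error commutes with $S$.*

*(b) Errors that commute with $S$ continue to do so through checks and gadgets. Their logical classes evolve as in $\mathcal C_{\ell+1}$, and their record is the image under $\iota$ of the record there.*

*(c) A physical round has zero record if and only if the incoming error commutes with the stabilizers of the full code. In that case the outgoing error does too, and it has the same logical class.*

*Proof.* (a) The opening tests read zero exactly when the ancilla errors lie in $S$. By (P1), the two travelers then report the $X$ and $Z$ syndromes of the data.

(b) The gates of each check and gadget preserve the code space and act on it as intended. In a test gadget, the two sweeps of each pair cancel. The records are given by (a) and Eq. (S1).

(c) Suppose the record is zero, and the error commutes with the block stabilizers of all levels below $\ell$. The second condition is empty for $\ell=0$. By (b), the error acts as a Pauli error in $\mathcal C_\ell$. Its record there is zero, since $\iota$ is injective.

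If $\ell<L$, the round of $\mathcal C_\ell$ opens with a check on every block, so (a) extends the condition by one level. At $\ell=L$, the opening tests show that the errors on the measure qubits are stabilizers. The closing tests then report the outer syndrome, which must vanish. The converse follows from (b) and the definition of $\mathcal C_L$. ∎

*Proof of Proposition 2.* Suppose an undetectable pattern has a fault-free round between two faulty ones. Its restriction to the earlier rounds has zero record up to and including the fault-free round. By Lemma S1(c), this restriction is undetectable on its own, so the pattern is not irreducible.

Fault-free rounds at the start have no effect. By Lemma S1(c), fault-free rounds at the end change neither the undetectability nor the logical class of a pattern or of any of its restrictions. ∎

## S3. Cutting a circuit into pieces

From now on, the stored qubits are maximally entangled with a reference. A pattern is then null exactly when its record is zero and its final state is ideal.

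We say that a pattern $f$ of $\mathcal C_\ell$ *lifts* to a pattern $\bar f$ of $\mathcal C_{\ell+1}$ if two conditions hold:

- the record of $f$ is $\iota$ applied to the record of $\bar f$;
- the final state of $f$ is the encoding of the final state of $\bar f$.

Lifts respect sums, and they compose across levels. A pattern that lifts to a null pattern is null.

Let $B$ be a set of locations of $\mathcal C_\ell$. Call a check *clean* if it contains no location of $B$. A *wire* joins two consecutive locations on the same register, so each wire of $\mathcal C_{\ell+1}$ carries four checks in $\mathcal C_\ell$.

If a wire has a clean check, we *cut* it by removing the first one. We also regard the start and end of the experiment as cuts. The circuit $\mathcal C_\ell$ then falls into *pieces*. A piece $\pi$ consists of the gadgets of a set $P_\pi$ of locations of $\mathcal C_{\ell+1}$ connected by uncut wires, together with all adjoining checks up to the cuts. Every location of $B$ lies in exactly one piece.

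**Lemma S2.** *Let $f$ be supported in $B$, with zero record and with a final error that commutes with $S$ on every block. Let $f_\pi$ be its restriction to a piece $\pi$.*

*(a) When the piece is run alone with faults $f_\pi$ and no incoming error, its record is in the image of $\iota$, and its outgoing errors commute with $S$.*

*(b) The pattern $f_\pi$ lifts to a pattern supported in $P_\pi$. This lift is determined by $f_\pi$, the cuts, and the operations at $P_\pi$.*

*Proof.* (a) Under $f$, the error at every cut commutes with $S$. At a clean check this follows from Lemma S1(a). At the start there is no error, and at the end it holds by assumption.

Regard the piece as a separate circuit, with its cuts as inputs and outputs. With the actual incoming errors and the faults $f_\pi$, it has zero record and outputs that commute with $S$. With the same incoming errors and no faults, Lemma S1(b) gives a record in the image of $\iota$ and outputs that commute with $S$. Pauli propagation is linear, so subtracting the two runs proves (a).

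(b) Write the record in (a) as $\iota(\zeta)$. Define $\bar f_\pi$ to flip the outcomes $\zeta$ of the tests in $P_\pi$. For each outgoing cut, let $\bar f_\pi$ also apply the logical class of the outgoing error, just after the preceding location of $P_\pi$.

By linearity, the effect of $f_\pi$ in the whole circuit is the sum of two parts. The first is the run in (a), stopped at the cuts. The second is the fault-free propagation of its outgoing errors through the rest of the circuit, including any later part of the same piece. By Lemma S1(b), these parts reproduce the outcome flips and the Pauli errors of $\bar f_\pi$, respectively. ∎

**Lemma S3.** *In the setting of Lemma S2, suppose $|P_\pi|=1$ and $\pi$ contains only one location of $B$. Then $f_\pi$ is null.*

*Proof.* Run the circuit with $f_\pi$ alone. No error enters the piece, so Lemma S2(a) applies. In particular, every flag in the piece reads zero.

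We may discard any factor of the error that stabilizes the ideal state. Doing so changes neither the outcomes, nor the final state, nor commutation with $S$ at the cuts. By (P2), fault-free sweeps then leave the data error unchanged, whatever errors the ancillas carry.

We first show that the fault leaves a data error on at most one register per block. For a fault outside a sweep, this is immediate, because each such location touches at most one register per block.

Consider a fault in an $X$ sweep; the $Z$ case is dual. The fault touches at most one data register directly. It can reach others only through an $X$ error $\xi\ne0$ on the traveler. There are three cases.

- If that error arises before stage 3, it produces the whole operator $X_J(\xi)$, which we discard.
- If it arises after stage 3, it does not reach the data during this sweep.
- If it arises during stage 3, the faulty location does not involve the flag. Stage 4 copies $\xi$ to the flag, and stage 5 reports it. This contradicts the zero reading of the flag.

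Next we show that this data error is trivial. Checks, idles, swaps and test gadgets do not spread it. In a CX gadget, $X$ errors spread only from the control block to the target block. The $X$ error on the control block thus reaches its outgoing cut on at most one data register. It commutes with $S$ there, so it is trivial, and nothing was copied to the target. The $X$ error on the target is then also confined to one data register, and is trivial for the same reason. For $Z$ errors, exchange control and target. For the other gadgets, commutation with $S$ gives the conclusion directly.

The remaining errors at the outgoing cuts lie on the ancillas and commute with $S$, so they belong to $S$. The outgoing state is therefore ideal.

Finally, the record can be nonzero only through some $\zeta_i$ in Eq. (S1). At least one of the two sweeps in that pair is fault-free. Since the data error is trivial, (P1) says that the traveler's two results in this sweep agree. Hence $\zeta_i=0$. ∎

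## S4. Counting irreducible patterns

For any physical pattern $F$, let $B_0$ be its support. Given $B_\ell$, cut $\mathcal C_\ell$ as in Sec. S3, and let $B_{\ell+1}$ be the union of $P_\pi$ over the pieces that meet $B_\ell$. Set $B(F)=B_L$. Let $\mathcal F$ consist of the patterns that satisfy

$$|B_\ell|\ge2|B_{\ell+1}|\qquad(0\le\ell<L).\tag{S2}$$

These definitions use only the arrangement of locations, so they are independent of $H$.

*Proof of Proposition 1(b).* Let $F$ be irreducible and harmful. Call two locations of $\mathcal C_\ell$ adjacent if a wire joins them. We prove the following claim by induction on $\ell$, and obtain Eq. (S2) along the way.

> $F$ is a disjoint sum of nonzero restrictions $F_K$, one for each connected component $K$ of $B_\ell$. Each $F_K$ lifts to a pattern $f_K$ of $\mathcal C_\ell$ supported in $K$. The patterns $f_K$ are determined by $F$ and the operations at $B_\ell$.

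For $\ell=0$, take $f_K=F_K$ to be the restriction of $F$ to $K$.

Assume the claim for some $\ell<L$, and put $f=\sum_Kf_K$. Since $F$ is undetectable and lifts to $f$, this pattern satisfies the hypotheses of Lemma S2 with $B=B_\ell$.

Different pieces are separated by clean checks, so each component $K$ lies within one piece. For a piece $\pi$ that meets $B_\ell$, the restriction

$$F_\pi=\sum_{K\subseteq\pi}F_K$$

is thus nonzero and lifts to $f_\pi$. We show that $\pi$ contains at least $2|P_\pi|$ locations of $B_\ell$.

- Suppose $|P_\pi|\ge2$. The piece has at least $|P_\pi|-1$ uncut wires, and all four checks on each of them meet $B_\ell$. This gives at least $4(|P_\pi|-1)\ge2|P_\pi|$ locations.
- Suppose $|P_\pi|=1$ and the piece contains only one location of $B_\ell$. By Lemma S3, $F_\pi$ is null, and hence undetectable. Irreducibility forces $F=F_\pi$, which contradicts the harmfulness of $F$.

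Summing over the disjoint pieces gives Eq. (S2).

By Lemma S2(b), each $F_\pi$ lifts further to a pattern supported in $P_\pi$. Each $P_\pi$ is connected, so we can group the pieces by the components of $B_{\ell+1}$. All operations in these pieces, including those at $B_\ell$, are fixed by the operations at $B_{\ell+1}$, because the checks do not depend on $H$. This proves the claim for $\ell+1$.

At $\ell=L$, the pattern $\sum_Kf_K$ is a lift of $F$. It is therefore harmful, with the same logical effect. It is determined by $F$ and the entries of $H$ used at $B_L$. ∎

*Proof of Proposition 1(a).* Define the neighborhood of a location of $\mathcal C_{\ell+1}$ to be its gadget, together with the four checks before it and the four checks after it on each of its blocks. The number of locations of $\mathcal C_\ell$ in a neighborhood is at most

$$2N_\ell\cdot6N_\ell^2+16\cdot6N_\ell^2\le24N_\ell^3=:V_\ell.$$

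By construction, $B_\ell$ lies in the union of the neighborhoods of the locations in $B_{\ell+1}$.

Put

$$c_\ell=64eV_\ell^2,\qquad\eta_\ell=2^{-2^\ell}/c_\ell.$$

This agrees with Eq. (5) at $\ell=0$. Since $c_{\ell+1}=64c_\ell$, we have

$$\eta_0=30z,\qquad\eta_{\ell+1}=eV_\ell^2\eta_\ell^2,\qquad V_\ell\eta_\ell\le1.\tag{S3}$$

Let $w_\ell(B)$ be the sum of $(2z)^{|F|}$ over the patterns that have $B_\ell=B$ and satisfy Eq. (S2) at all levels below $\ell$. We show by induction that $w_\ell(B)\le\eta_\ell^{|B|}$.

A physical location admits at most 15 nontrivial faults, so $w_0(B)\le(30z)^{|B|}$.

For the inductive step, fix a set $\bar B$ of $j$ locations of $\mathcal C_{\ell+1}$. Let $U$ be the union of their neighborhoods, so that $|U|\le V_\ell j$. Using Eq. (S3),

$$
\begin{aligned}
w_{\ell+1}(\bar B)&\le\sum_{B\subseteq U,\ |B|\ge2j}\eta_\ell^{|B|}
\le(V_\ell\eta_\ell)^{2j}\sum_{B\subseteq U}V_\ell^{-|B|}\\
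&\le(V_\ell\eta_\ell)^{2j}\left(1+\frac1{V_\ell}\right)^{V_\ell j}
\le\eta_{\ell+1}^{\,j}.
\end{aligned}
$$

Finally, $2^L\ge2\log_2n$ and $c_L\ge40$, so $\eta_L\le1/(40n^2)$. ∎

## S5. Overview of error suppression guarantees

Table S1 compares the scaling of the memories discussed in the main text, at a fixed physical error rate below their respective thresholds.

**Table S1.** Logical qubits and logical error per round for $n$ physical qubits.

| Scheme | Connectivity | Errors handled | Logical qubits | Error per round |
|---|---|---|---|---|
| Repetition code [1] | 1D | bit or phase | 1 | $e^{-\Theta(n)}$ |
| Surface code [4] | 2D | both | 1 | $e^{-\Theta(\sqrt n)}$ |
| Concatenation [6] | 1D | both | 1 | $e^{-\Omega(n^\alpha)}$, $\alpha<1$ |
| Gidney and Bergamaschi [7] | 1D | both | $>n/20$ | $e^{-\exp(\Omega(\log^{1/3}n))}$ |
| Quantum Tanner codes [8] | long-range | both | $\Theta(n)$ | $e^{-\Theta(n)}$ |
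| This work | 1D | both | $\ge Rn$, any $R<1$ | $e^{-\Theta(n)}$ |
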